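\documentclass{article}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathcal{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}

\title{Stochastic Jobs Can Be Scheduled Near-Optimally\\ on Slightly More Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-preemptive scheduling of $n$ independent stochastic jobs on $m$ identical machines. The objective is the expected total weighted completion time, and the benchmark is the optimal adaptive policy. The value of this benchmark is \#P-hard to compute, and known approximation guarantees either restrict the distributions or grow with the size of the instance. We show that a small surplus of machines removes both limitations. For every $\eps>0$, we compute in polynomial time a policy for $\lceil(1+\eps)m\rceil$ machines whose expected cost is at most $1+\eps$ times the optimum for $m$ machines. This holds for arbitrary finite distributions, weights and release dates, and for every $m$. For $m\le1/\eps$ it uses a single extra machine. With this many machines, the previous guarantees were $O(\log^2n)$ in general and $O(1)$ for $m=\Omega(\log n)$, both for unit weights. Our result follows from an approximation scheme that uses no extra machines, and whose additive error is an arbitrarily small fraction of the optimum for slightly fewer machines.
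\end{abstract}

\section{Introduction}

This paper asks how well an optimal policy for stochastic parallel machine scheduling can be approximated when the processing times may be arbitrarily variable. For deterministic jobs, the total weighted completion time on identical machines admits a polynomial-time approximation scheme~\cite{SW00}, also with release dates~\cite{Afrati}. For stochastic jobs, Moseley, Pruhs, Uetz and Zhou~\cite{MPUZ} recently showed that the optimal expected cost is \#P-hard to compute, even for unit weights and two-point distributions. They also point out that constant-factor guarantees are known only under strong assumptions on the distributions.

The model is as follows. A set $J$ of $n$ jobs is to be scheduled without preemption on $m$ identical machines. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$ and a random processing time $X_j\ge0$ with mean $\mu_j$. The $X_j$ are independent. Each has finite support, and its values and probabilities are listed in the input as rational numbers. If $S_j$ and $C_j=S_j+X_j$ are the start and completion times under a policy, its expected cost is
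\[
\E\Bigl[\sum\nolimits_j w_jC_j\Bigr].
\]
We write $\OPT_m$ for the least expected cost of an adaptive policy on $m$ machines.

Most guarantees for this problem, starting with~\cite{MSU99}, depend on an upper bound $\Delta$ on the squared coefficients of variation. Without release dates they have been improved to $O(\Delta)$ with smaller constants~\cite{JS18}, and recently to $O(\sqrt\Delta)$~\cite{ASV26}. Guarantees that do not depend on $\Delta$ are much weaker. For general distributions and unit weights, Im, Moseley and Pruhs~\cite{IMP15} obtain $O(\log^2n+m\log n)$. For general weights, \cite{ASV26} lists the existence of distribution-independent guarantees as a major open question.

One source of difficulty is that a few unexpectedly long jobs can block all machines. The optimum can therefore be extremely sensitive to $m$~\cite{GMZ23}. This makes it natural to follow~\cite{IMP15} and grant the algorithm a small surplus of machines:
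\begin{quote}
\emph{With slightly more machines, can an efficiently computable policy come arbitrarily close to the optimal adaptive policy, for all distributions and all weights?}
\end{quote}
We show that it can.

\subsection{Our Results}

Our main result, Theorem~\ref{thm:main}, is the following. Fix $\eps,\gamma>0$, and let $k$ be an integer with $1\le k\le(1-\gamma)m$. In time $f(\eps,\gamma)$ times a fixed polynomial in the input size, we compute a policy for $m$ machines with expected cost at most
\begin{equation}\label{eq:main}
\OPT_m+\eps\cdot\OPT_k .
\end{equation}
Hence $\lceil(1+\eps)m\rceil$ machines suffice to achieve $(1+\eps)\OPT_m$ (Corollary~\ref{cor:aug}). Moreover, \eqref{eq:main} is an approximation scheme without extra machines whenever $\OPT_k=O(\OPT_m)$. For every set of jobs, this is the case for most values of $m$ on a logarithmic scale (Corollary~\ref{cor:most}).

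The proof starts from a constant-factor guarantee, achieved by a simple list policy. The list is built so that for each $u$, the chance that $k$ early jobs are all longer than $u$ decays almost like $1/u$. By log-concavity, the chance that $m$ of them are longer than $u$ then decays like a strictly higher power of $1/u$. Thus events of small probability contribute little to the cost of the list, however heavy the tails are. We use this list as a fallback for two near-optimal policies, one for large $m$ and one for bounded $m$.

The result has two limitations. It does not give a constant factor on exactly $m$ machines for all instances, because $\OPT_k/\OPT_m$ is unbounded. Also, the function $f$ grows like a tower of exponentials. The constant-factor policy is polynomial in $1/\gamma$.

\subsection{Scheduling Policies and Free Times}\label{sec:prelim}

A policy starts jobs one at a time, at non-decreasing times. It may start $j$ at time $t\ge r_j$ if fewer than $m$ previously started jobs are unfinished at $t$. This applies also to jobs of length zero. A policy learns $X_j$ when $j$ completes, and it may idle and toss coins; see~\cite{MRW84}. We use three standard properties.
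\begin{itemize}
\item The coins and the processing times of the jobs started so far determine which job starts next, and when. The processing times of the other jobs are independent of these data. In particular, $S_j$ is independent of $X_j$.
\item A policy for $J$ yields a policy for any subset of $J$, by simulating the missing jobs. So if $J$ is partitioned into sets $J_i$, then $\sum_i\OPT_m(J_i)\le\OPT_m$.
\item After the last release date, nothing is gained by leaving all machines idle. So an optimal policy starts all jobs by time $T_{\max}:=\max_jr_j+\sum_j\max X_j$.
\end{itemize}

\emph{List scheduling} takes the jobs in a given order. It starts each job as early as possible, but not before its predecessor and not before the job is \emph{eligible}. Unless stated otherwise, job $j$ is eligible from $r_j$ on.

For $P\subseteq J$, let $w(P)=\sum_{j\in P}w_j$, and define the random variables
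\[
N_P(u)=|\{j\in P: X_j>u\}|,\qquad
F_m(P)=\max\Bigl\{T\ge0:\ \sum\nolimits_{j\in P}\min(X_j,T)\ge mT\Bigr\}.
\]
The \emph{free time} $F_m(P)$ bounds how long the jobs of $P$ can keep $m$ machines busy. The following observations are proved in Appendix~\ref{app:facts}.

\begin{fact}\label{fact:free}
\begin{enumerate}
\item[(i)] $F_m(P)$ is monotone in $P$, and $\sum_{j\in P}\min(X_j,T)\ge mT$ for all $0\le T\le F_m(P)$.
\item[(ii)] If $m$ jobs of $P$ are in process at each time in a set of measure $T$, then $T\le F_m(P)$.
\item[(iii)] Suppose list scheduling is in use from time $e$ on, job $j$ and its predecessors are eligible by time $e$, and all jobs started before $j$ are in $P$. Then $S_j\le e+F_m(P)$.
\item[(iv)] List scheduling starts every job no later than any feasible schedule that starts the jobs in the same order.
\end{enumerate}
\end{fact}

\subsection{Relation to Existing Upper Bounds}

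The closest work is~\cite{IMP15}, which treats unit weights. With $(1+\eps)m$ machines it obtains a constant factor for $m=\Omega(\log n)$, by randomized rounding of a linear program, and $O(\log^2n)$ for all $m$. We improve both bounds to $1+\eps$, and allow weights and release dates.

Without extra machines, stronger results are known for Bernoulli jobs with unit weights. These include an $\widetilde O(\sqrt m)$-approximation~\cite{GMZ23} and an approximation scheme for a constant number of sizes~\cite{AHSU25}. Most recently, Hwang~\cite{Hwang} gave a quasi-polynomial approximation scheme and a polynomial-time $m$-approximation. These algorithms use that a Bernoulli job reveals its length when it starts. Hwang also shows that every list loses a factor $\Omega(\log n)$ on some two-machine instances. So the extra machines are necessary for our constant-factor list policy.

Several of our tools come from earlier work. Deferring a small set of jobs at each scale appears in~\cite{IMP15,GMZ23}, and free times are from~\cite{GMZ23}. Bounds similar to $F_m$ are used in~\cite{Hwang,ASV26}. The interchange argument in Lemma~\ref{lem:scale} follows~\cite{Smith,Rothkopf}. Section~\ref{sec:many} uses a variant of the time-indexed linear program of~\cite{SSU16}. Stretching time and separating time scales are standard in deterministic schemes~\cite{Afrati,SW00}. Grouping small stochastic jobs by rounded distributions is familiar from stochastic knapsack~\cite{BGK11,LY13,FLX18}.

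\subsection{Paper Organization}

Section~\ref{sec:list} constructs the fallback list. Sections~\ref{sec:many} and~\ref{sec:few} use it to prove~\eqref{eq:main} for large and for bounded $m$, and Section~\ref{sec:main} combines the two cases. Throughout, $\eps,\gamma\in(0,\frac12]$ are rational, $1\le k\le(1-\gamma)m$, and $Z:=\OPT_k\ge\OPT_m$. A power of two is a number $2^i$ with $i\in\mathbb Z$.

\section{A list that is robust against rare events}\label{sec:list}

We assign to every job a time scale $t_j$, and we write $P_t=\{j:t_j\le t\}$.

\begin{theorem}\label{thm:list}
Let $\beta=\gamma/16$. There is a constant $1\le c=O(\gamma^{-2})$ such that one can compute, in polynomial time, powers of two $t_j\ge\max(r_j,\mu_j)$ with the following properties for every power of two $t$.
\begin{enumerate}
\item[(a)] $\sum_jw_jt_j=O(1/\gamma)\cdot Z$.
\item[(b)] $\sum_{j\in P_t}\E[\min(X_j,t)]\le5mt$.
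\item[(c)] $\E[F_m(P_t)\one_\ev]\le c\,t\,\Pr[\ev]^\beta$ for every event $\ev$.
\end{enumerate}
\end{theorem}

The event in (c) may depend on the processing times and on any other randomness. We assume $\sum_jw_j(r_j+\mu_j)>0$, as the problem is trivial otherwise. By Fact~\ref{fact:free}(iii) and (c), list scheduling on $m$ machines in order of $t_j$ gives
\begin{equation}\label{eq:list}
\E[S_j]\le t_j+\E[F_m(P_{t_j})]\le(1+c)\,t_j ,
\end{equation}
also when applied to a subset of the jobs. By (a), this list has expected cost $O(\gamma^{-3})\cdot Z$.

For the proof, let $S_j^*$ be the start times of an optimal policy on $k$ machines. We define two kinds of deferred sets, and bound their weights in terms of this policy.

\medskip\noindent\textbf{Deferring jobs that may block.} For $u>0$ and $q\in(0,1)$, sort the jobs by non-decreasing $\Pr[X_j>u]/w_j$. Let $Q$ be the longest prefix with $\Pr[N_Q(u)\ge k]\le q$, and let $R(u,q)=J\setminus Q$.

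\begin{lemma}\label{lem:scale}
$q\cdot w(R(u,q))\le\sum_jw_j\bigl(\Pr[S_j^*>u]+\Pr[X_j>u]\bigr)$.
\end{lemma}
\begin{proof}
Let $p_j=\Pr[X_j>u]$ and $\varphi(N)=\one[N\ge k]$. Given an order of the jobs, charge each job $j$ the amount $w_j\varphi(N)$, where $N$ is the number of jobs before $j$ that are longer than $u$. In the order in which the optimal policy starts the jobs, $j$ is charged only if $S_j^*>u$. Indeed, up to time $u$ the $k$ earlier jobs would all be unfinished.

We claim that the sorted order minimizes the expected total charge among all adaptive orders. Let $a,b$ be adjacent in a fixed order, and let $N$ count the jobs before both that are longer than $u$. Putting $a$ first rather than $b$ changes the expected charge by
\[
(w_bp_a-w_ap_b)\,\E[\varphi(N+1)-\varphi(N)] .
\]
So the sorted order is the best fixed order, for every set of remaining jobs and every initial value of the count. Now use induction on the number of remaining jobs. Whichever job an adaptive order takes next, it is best to continue in sorted order. The result is a fixed order, and the claim follows.

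Number the jobs in sorted order, and write $[j]=\{1,\dots,j\}$. We have shown that
\[
\sum\nolimits_jw_j\Pr[N_{[j-1]}(u)\ge k]\le\sum\nolimits_jw_j\Pr[S_j^*>u].
\]
Finally, each $j\in R(u,q)$ satisfies $q<\Pr[N_{[j]}(u)\ge k]\le\Pr[N_{[j-1]}(u)\ge k]+p_j$.
\end{proof}

\noindent\textbf{Deferring volume.} For $t>0$, let $y_j=\E[\min(X_j,t)]$, and sort the jobs by non-decreasing $y_j/w_j$. Let $Q$ be the longest prefix with $y(Q):=\sum_{j\in Q}y_j\le5kt$, and let $R'(t)=J\setminus Q$.

\begin{lemma}\label{lem:volume}
$w(R'(t))\le2\sum_jw_j\Pr[S_j^*>t]$.
\end{lemma}
\begin{proof}
Let $G=\{j:\Pr[S_j^*\le t]\ge\frac12\}$. A job that starts by time $t$ receives at least $\min(X_j,t)$ units of processing by time $2t$. Hence $\sum_j\Pr[S_j^*\le t]\,y_j\le2kt$, and so $y(G)\le4kt$.

If $R'(t)\neq\emptyset$, then $y(Q)>5kt-t\ge y(G)$. Since $Q$ consists of the jobs with the most weight per unit of $y$, this gives $w(Q)\ge w(G)$. Thus $w(R'(t))\le w(J\setminus G)$, which is at most the claimed bound.
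\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $\alpha=\gamma/6$ and $q_i=2^{-1-\lceil(1-\alpha)i\rceil}$ for $i\ge0$. Let $t_0$ be the largest power of two with $t_0\,w(J)\le\sum_jw_j(r_j+\mu_j)$, and note that the right-hand side is at most $Z$. For each power of two $t\ge t_0$, define
\[
R_t=R'(t)\cup\bigcup\nolimits_{i\ge0}R(2^it,q_i).
\]
Let $t_j$ be the smallest power of two that is at least $\max(t_0,r_j,\mu_j)$ and larger than every $t$ with $j\in R_t$. The sets $R(u,q)$ and $R'(u)$ are empty for $u\ge T_{\max}$, so only polynomially many of them matter. The distributions of the $N_Q(u)$ can be computed by convolution. Hence the $t_j$ can be computed in polynomial time.

The powers of two below $x$ sum to at most $2x$. Therefore Lemma~\ref{lem:volume} gives $\sum_tt\,w(R'(t))\le4Z$, and Lemma~\ref{lem:scale} gives $\sum_uu\,w(R(u,q_i))\le2Z/q_i$. It follows that
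\[
\sum_tt\,w(R_t)\le4Z+\sum_{i\ge0}\frac{2^{-i}\cdot2Z}{q_i}\le4Z+8Z\sum_{i\ge0}2^{-\alpha i}=O(Z/\gamma).
\]
As $t_j\le2\bigl(t_0+r_j+\mu_j+\sum_{t:\,j\in R_t}t\bigr)$, this proves (a).

For $t<t_0$ the set $P_t$ is empty. Otherwise it is disjoint from $R_t$. This proves (b). Writing $N(u)=N_{P_t}(u)$, it also gives
\begin{equation}\label{eq:tail}
\Pr[N(u)\ge k]\le q_i\qquad\text{for all }u\ge2^it .
\end{equation}

It remains to prove (c). Let $\ell=\lceil(1-\gamma/2)m\rceil-1$. Then $m-\ell\ge\gamma m/2$ and $\ell+1\ge(1+\gamma/2)k$. For $F=F_m(P_t)$ we have
\[
mF\le\int_0^FN(u)\,du\le\ell F+\int_0^\infty(N(u)-\ell)^+\,du .
\]
So for every $U=2^I$ with $I\ge0$,
\begin{equation}\label{eq:split}
\frac{\gamma m}{2}\,F\le V+V',\qquad V=\sum_{j\in P_t}\min(X_j,Ut),\quad V'=\int_{Ut}^\infty(N(u)-\ell)^+\,du .
\end{equation}
By (b), $\E[V]\le5Umt$. The variance of $V$ is at most $Ut\,\E[V]$, and hence $\E[V^2]\le30(Umt)^2$.

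To bound $V'$, recall that a sum $N$ of independent indicators has a log-concave distribution~\cite{KG71}. Consequently $\Pr[N\ge s+1]/\Pr[N\ge s]$ is non-increasing in $s$. Since $\Pr[N\ge0]=1$, this implies $\Pr[N\ge s]\le\Pr[N\ge k]^{s/k}$ for $s\ge k$. For $u\ge2^it$, \eqref{eq:tail} now yields
\[
\E[(N(u)-\ell)^+]\le\sum_{s>\ell}q_i^{s/k}\le\frac{q_i^{1+\gamma/2}}{1-2^{-1/k}}\le2k\cdot2^{-(1+\gamma/4)i}.
\]
Here we used $1-2^{-1/k}\ge1/(2k)$ and $(1-\alpha)(1+\gamma/2)\ge1+\gamma/4$. Summing over the intervals $[2^it,2^{i+1}t)$ with $i\ge I$ gives $\E[V']=O(mt/\gamma)\cdot U^{-\gamma/4}$.

Let $\Pr[\ev]>0$, and let $U$ be the smallest power of two that is at least $\Pr[\ev]^{-1/4}$. By Cauchy--Schwarz, $\E[V\one_\ev]=O(mt)\cdot\Pr[\ev]^{1/4}$. Also $\E[V']=O(mt/\gamma)\cdot\Pr[\ev]^{\gamma/16}$. Inserting both bounds into \eqref{eq:split} proves (c).
\end{proof}

From now on, the constants in $O(\cdot)$ may depend on $\gamma$. In particular, $\sum_jw_jt_j=O(Z)$.

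\section{Many machines}\label{sec:many}

When $m$ is large, a randomly drawn list is already near-optimal.

\begin{theorem}\label{thm:many}
There is $m_0=m_0(\eps,\gamma)$ such that for $m\ge m_0$ one can compute, in polynomial time, a randomized list policy with expected cost at most $\OPT_m+O(\eps)Z$.
\end{theorem}

We use the parameters
\[
\delta=\frac{\eps\gamma}2,\qquad \Lambda=\Bigl\lceil\frac4{\eps^2\gamma}\Bigr\rceil,\qquad \eta=\eps\,3^{-\Lambda},\qquad M=\Bigl\lceil\frac{12}{\eps\gamma}\Bigr\rceil,\qquad \rho=1+\frac1{M^2}.
\]
A \emph{plan} consists of random times $s_j$ that are independent of each other and of the processing times. Its \emph{load} at time $T$ is
\[
\lambda(T)=\sum\nolimits_j\Pr[s_j\le T<s_j+X_j].
\]

\begin{lemma}\label{lem:plan}
One can compute in polynomial time a plan with continuous distributions such that $s_j\ge\max(r_j,\eta t_j)$ for all $j$, $\lambda(T)\le(1-\delta)m$ for all $T$, and $\sum_jw_j(\E[s_j]+\mu_j)\le\OPT_m+O(\eps)Z$.
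\end{lemma}
\begin{proof}
Let $s_j$ be uniform on $I_g=[\rho^g,\rho^{g+1})$ with probability $x_{jg}$. Here $g$ ranges over the integers with $\max(r_j,\eta t_j)\le\rho^g\le4(T_{\max}+t_j)$. The cost and the load are linear in $x$. As a function of $T$, the load is continuous and piecewise linear, with breakpoints $\rho^g+p$, where $p$ is $0$ or a possible processing time. So the cheapest plan of this form with load at most $(1-\delta)m$ is given by a linear program of polynomial size.

We construct a cheap feasible solution in three steps. Cost and load depend only on the marginal distributions of the $s_j$, so dependencies between jobs are harmless.

\emph{Mixing.} With probability $1-\eps$ run an optimal policy for $m$ machines, and otherwise one for $k$ machines. Call the start times $S_j^0$. The expected cost is at most $\OPT_m+\eps Z$. At any time, the expected number of jobs in process is at most $(1-\eps)m+\eps k\le(1-2\delta)m$.

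\emph{Delaying.} Let $s_j'=\max\{(1+\eps)S_j^0,\,Ut_j\}$, where $\ln U$ is uniform on $[\ln\eta,\ln\eps]$ and independent of everything else. Fix $T>0$, and let $T'=T/(1+\eps)$. If $s_j'\le T<s_j'+X_j$, then $S_j^0\le T'$, and there are two cases.
\begin{itemize}
\item $S_j^0+X_j>T'$. Then $j$ is in process at time $T'$. The expected number of such jobs is at most $(1-2\delta)m$.
\item $S_j^0+X_j\le T'$. Then $(1+\eps)S_j^0+X_j\le T$, so $Ut_j=s_j'\in(T-X_j,T]$. Given $S_j^0$ and $X_j\le T'$, this has probability at most
\[
\frac1\Lambda\ln\frac{T}{T-X_j}\le\frac{X_j}{\Lambda(T-X_j)}\le\frac{X_j}{\Lambda\eps T'} .
\]
The jobs completed by time $T'$ have total length at most $mT'$. So this case adds at most $m/(\eps\Lambda)\le\delta m/2$ to the load.
\end{itemize}
Thus the times $s_j'$ have load at most $(1-3\delta/2)m$.

\emph{Smoothing.} Let $g$ be minimal with $\rho^g\ge s_j'$. Pick one of $I_g,\dots,I_{g+M-1}$ uniformly at random, and let $s_j$ be uniform on it. Then $s_j'\le s_j\le\rho^{M+1}s_j'\le(1+\eps)s_j'$. Given $s_j'$, the density of $s_j$ at a point $x$ is at most $\rho/(Mx\ln\rho)$. This is at most $1+3/M$ times the density of $Vs_j'$, where $\ln V$ is uniform on $[0,(M+1)\ln\rho]$.

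For fixed $V\ge1$, the inequalities $Vs_j'\le T<Vs_j'+X_j$ imply $s_j'\le T/V<s_j'+X_j$. Hence the load of the $s_j$ is at most $(1+3/M)(1-3\delta/2)m\le(1-\delta)m$. Finally, $s_j\le(1+\eps)\bigl((1+\eps)S_j^0+\eps t_j\bigr)$, which gives the bound on the cost.
\end{proof}

\noindent\textbf{The policy.} Sample the times $s_j$, and use list scheduling in increasing order of $s_j$. To sample this order, it suffices to draw an interval $I_g$ for each job and to break ties uniformly at random.

\medskip
For the analysis, let $m_2=\lceil\delta m/2\rceil$ and $m_1=m-m_2$. Call job $i$ \emph{rejected} if at least $m_1$ jobs $i'$ satisfy $s_{i'}<s_i<s_{i'}+X_{i'}$. Call it \emph{accepted} otherwise.

\begin{lemma}\label{lem:pause}
In every realization, $S_j\le s_j+F_{m_2}(P)$, where $P$ is the set of rejected jobs before $j$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:free}(iv), it suffices to exhibit some schedule with the same order that meets this bound. Number the jobs in list order. Start job $j$ at time $s_j+d_j$, where $d_0=0$ and $d_j$ is defined as follows. If $j$ is accepted, let $d_j=d_{j-1}$. If $j$ is rejected, let $d_j$ be the least $d\ge d_{j-1}$ such that fewer than $m_2$ earlier rejected jobs are unfinished at time $s_j+d$.

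The rejected jobs fit on $m_2$ machines by construction. If an earlier job $i$ is unfinished at time $s_j+d_j$, then $s_i+X_i>s_j$, because $d_i\le d_j$. So the accepted jobs fit on $m_1$ machines, and the schedule is feasible.

The intervals $[s_i+d_{i-1},s_i+d_i)$ for $i\le j$ are disjoint and have total length $d_j$. Throughout these intervals, $m_2$ jobs of $P$ are in process. Fact~\ref{fact:free}(ii) gives $d_j\le F_{m_2}(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $m\ge8/\delta$. Fix a job $j$ and condition on $s_j=s$. Let $t$ be the power of two in $[s/\eta,2s/\eta)$. All jobs before $j$ belong to $P_t$, because $s_i\ge\eta t_i$.

Consider $i\ne j$, and condition also on $s_i$ and $X_i$. The number of jobs $i'\ne j$ with $s_{i'}<s_i<s_{i'}+X_{i'}$ is a sum of independent indicators with mean at most $(1-\delta)m$. For $i$ to be rejected, it must be at least $m_1-1\ge(1-\delta)m+\delta m/4$. By Chebyshev's inequality, this has probability at most $16/(\delta^2m)$.

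Let $\ev$ be the event $S_j>(1+\eps)s$. On $\ev$, Lemma~\ref{lem:pause} and Fact~\ref{fact:free}(i) show that the rejected jobs $i\in P_t\setminus\{j\}$ satisfy $\sum_i\min(X_i,\eps s)\ge m_2\eps s$. As $\eps s\le t$, Theorem~\ref{thm:list}(b) bounds the expectation of this sum by $5mt\cdot16/(\delta^2m)$. By Markov's inequality,
\[
\Pr[\ev]\le\frac{320}{\delta^3\eps\eta\,m}.
\]
In any case $S_j\le s+F_m(P_t)$, by Fact~\ref{fact:free}(iii). So Theorem~\ref{thm:list}(c) gives
\[
\E[S_j\mid s_j=s]\le(1+\eps)s+\frac{2cs}{\eta}\Bigl(\frac{320}{\delta^3\eps\eta\,m}\Bigr)^{\beta}.
\]
For $m\ge m_0(\eps,\gamma)$ this is at most $(1+2\eps)s$. Lemma~\ref{lem:plan} completes the proof.
\end{proof}

\section{Few machines}\label{sec:few}

For bounded $m$, our policy adapts the order of the jobs to what it observes.

\begin{theorem}\label{thm:few}
In time $f(\eps,\gamma,m)$ times a fixed polynomial, one can compute a policy with expected cost at most $\OPT_m+O(\eps)Z$.
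\end{theorem}

The proof splits the instance into subproblems, each of which lives on a bounded time horizon. These are solved by the following lemma, which we prove in Section~\ref{sec:horizon}. Its policy may leave jobs unstarted, in which case $S_j=\infty$.

\begin{lemma}\label{lem:horizon}
Let $\delta,H>0$, and consider jobs of total weight $W$ with $\sum_j\E[\min(X_j,H)]\le5mH$. In time $f(m,\delta)$ times a fixed polynomial, one can compute a deterministic policy that minimizes $\E[\sum_jw_j\min(S_j,H)]$ up to an additive error $\delta WH$.
\end{lemma}

\subsection{Separating the time scales}

We first show that jobs of a small scale are unlikely to be still running at a much larger scale.

\begin{lemma}\label{lem:finish}
Let $\pi\in(0,1)$ and $K>c\,(4m/\pi)^m$. For every power of two $t$, the probability that some job in $P_t$ is longer than $Kt$ is at most $\pi$.
\end{lemma}
\begin{proof}
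For $j\in P_t$, let $p_j=\Pr[X_j>Kt]$. Since $\mu_j\le t$, we have $p_j\le1/K\le\pi/(2m)$. Suppose that $\sum_jp_j>\pi$. Then we can greedily form $m$ disjoint groups, in each of which the $p_j$ sum to a value in $[\pi/(2m),\pi/m]$. Each group contains a job longer than $Kt$ with probability at least $\pi/(4m)$, independently of the others. If all groups do, then $F_m(P_t)\ge Kt$. Hence $\E[F_m(P_t)]\ge Kt\,(\pi/(4m))^m>ct$, which contradicts Theorem~\ref{thm:list}(c).
\end{proof}

\noindent\textbf{Parameters.} We choose $\pi$ and integers $K,L,K'\ge1$, in this order, such that
\[
\pi^\beta\le\eps,\qquad K>c\,(4m/\pi)^m,\qquad \eps L\ge K+(1+c)\Bigl(1+\frac1\eps\Bigr),\qquad (1+c)\,2^L\Bigl(\frac{2+c}{K'}\Bigr)^\beta\le\eps .
\]

\noindent\textbf{Windows.} For a shift $\xi\in\{0,\dots,L-1\}$ and $i\in\mathbb Z$, define
\[
a_i=2^{\xi+iL},\qquad J_i=\{j:a_{i-1}<t_j\le a_i\},\qquad W_i=w(\{j:t_j>a_i\}),\qquad\Phi_i=\sum\nolimits_{j\in J_i}w_jt_j .
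\]
The powers of two below $t_j$ sum to $t_j$. By averaging over $\xi$, we can therefore choose a shift with
\begin{equation}\label{eq:shift}
\sum\nolimits_ia_iW_i\le\frac1L\sum\nolimits_jw_jt_j .
\end{equation}

Let $H_i=K'a_i$. By Theorem~\ref{thm:list}(b), Lemma~\ref{lem:horizon} applies to $J_i$ with horizon $H_i$. We apply it with $\delta=\eps2^{-L}/K'$ and obtain a policy $\Pi_i$. Let $\tilde S_j$ be the start time of $j\in J_i$ when $\Pi_i$ is run on its own, on the realized processing times. Define
\[
T_i=\E\Bigl[\sum\nolimits_{j\in J_i}w_j\min(\tilde S_j,H_i)\Bigr],\qquad O_i=\OPT_m(J_i)-\sum\nolimits_{j\in J_i}w_j\mu_j .
\]
We have $a_iw(J_i)\le2^L\Phi_i$, and $O_i\le(1+c)\Phi_i$ by~\eqref{eq:list}. Hence
\begin{equation}\label{eq:Ti}
T_i\le O_i+\eps\Phi_i\le(2+c)\Phi_i .
\end{equation}

\noindent\textbf{The policy.} There is one phase for each $i$, from the first non-empty window to the last. Phase $i$ begins at a random time $B_i$, which is $0$ for the first phase.
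\begin{enumerate}
\item If no job is in process at time $B_i$, run $\Pi_i$ with its clock started at $B_i$. Stop it as soon as time $H_i$ has elapsed or the unstarted jobs of $J_i$ have total weight at most $W_i/\eps$. Let $\sigma_i$ be the elapsed time. From time $B_i+\sigma_i+a_i$ on, list schedule the leftover jobs of $J_i$ in any order.
\item Otherwise set $\sigma_i=0$, and list schedule $J_i$ in order of $t_j$, with job $j$ eligible from $B_i+t_j$ on.
\end{enumerate}
Let $B_{i+1}$ be $Ka_i$ plus the time of the last start in phase $i$, or $B_i+Ka_i$ if $J_i$ is empty. Release dates are respected because $r_j\le t_j$.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Let $F_i=F_m(P_{a_i})$. We bound the two parts of
\[
\sum\nolimits_jw_jS_j=\sum\nolimits_i\sum\nolimits_{j\in J_i}w_j(S_j-B_i)+\sum\nolimits_iW_i(B_{i+1}-B_i).
\]

\emph{Waiting in case 1.} A job started by $\Pi_i$ has $S_j-B_i=\min(\tilde S_j,H_i)$. A leftover job has $S_j-B_i\le\min(\tilde S_j,H_i)+a_i+F_i$, by Fact~\ref{fact:free}(iii). Either the leftover jobs have total weight at most $W_i/\eps$, or they all satisfy $\tilde S_j\ge H_i$. Let $\pi_j=\Pr[\tilde S_j\ge H_i]$. By Theorem~\ref{thm:list}(c), case 1 contributes in expectation at most
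\[
T_i+(1+c)\,a_iW_i/\eps+(1+c)\,a_i\sum\nolimits_{j\in J_i}w_j\pi_j^\beta .
\]
By \eqref{eq:Ti}, $\sum_{j\in J_i}w_j\pi_j\le T_i/H_i\le(2+c)\,w(J_i)/K'$. Jensen's inequality and the choice of $K'$ therefore bound the last term by $\eps2^{-L}a_iw(J_i)\le\eps\Phi_i$.

\emph{Waiting in case 2.} This case occurs only if some job of $P_{a_{i-1}}$ is longer than $Ka_{i-1}$. By Lemma~\ref{lem:finish}, it has probability at most $\pi$. Here $S_j-B_i\le t_j+F_m(P_{t_j})$. So by Theorem~\ref{thm:list}(c), case 2 contributes at most $(1+c)\pi^\beta\Phi_i\le(1+c)\eps\Phi_i$.

\emph{Delay of later phases.} In both cases, $B_{i+1}-B_i\le\sigma_i+a_i+F_i+Ka_i$. While $\Pi_i$ runs, the unstarted weight of $J_i$ exceeds $W_i/\eps$. Hence $W_i\E[\sigma_i]\le\eps T_i$, and
\[
W_i\,\E[B_{i+1}-B_i]\le\eps T_i+(1+c+K)\,a_iW_i .
\]

Adding the three bounds and using the choice of $L$, we obtain
\[
\E\Bigl[\sum\nolimits_jw_jS_j\Bigr]\le\sum\nolimits_i\Bigl((1+\eps)T_i+(2+c)\eps\Phi_i+\eps L\,a_iW_i\Bigr)\le\sum\nolimits_iO_i+O(\eps)\sum\nolimits_jw_jt_j ,
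\]
where the last step uses \eqref{eq:shift} and \eqref{eq:Ti}. Since $\sum_i\OPT_m(J_i)\le\OPT_m$, adding $\sum_jw_j\mu_j$ gives the claimed bound. The number of phases is polynomial in the input size.
\end{proof}

\subsection{Solving one window}\label{sec:horizon}

We now prove Lemma~\ref{lem:horizon}. Scale so that $H=W=1$, and assume $\delta\le\frac12$. The task is then to maximize the expected \emph{reward} $\sum_jw_j(1-S_j)^+$. Let $R^*$ be its optimal value. Jobs with $r_j\ge1$ can be ignored. We will reach $R^*-O(m\delta)$, which suffices after rescaling $\delta$.

We first relax the problem to a discrete game, then reduce the game to constant size, and finally turn an optimal strategy back into a policy.

\medskip\noindent\textbf{Parameters.} For a power of two $h\le\delta$, let
\[
D=\frac1h,\quad \zeta=\delta h,\quad A=1+5m+5mD,\quad \tau=D\Bigl(1+\frac{A(D+2)}{\zeta}\Bigr)^{D+2},\quad \kappa=\frac{\delta^2\zeta^2}{2A\tau^2},\quad N=\frac A\kappa .
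\]
Let $\theta=\theta(h)$ be the largest power of two that is at most $\delta^2\zeta^2/(5mN)$. None of these numbers depends on the jobs.

We choose $h$ so that processing times between $\theta$ and $h$ are negligible. Let $\nu(u)=\sum_j\Pr[X_j>u]$, so that $\int_0^1\nu\le5m$. Let $h_1$ be the largest power of two with $h_1\le\delta$, and let $h_{i+1}=\theta(h_i)/2$. One of the first $\lceil10m/\delta\rceil$ terms $h$ of this sequence satisfies $\int_{\theta/2}^h\nu\le\delta/2$. We fix this $h$. Then
\begin{equation}\label{eq:gap}
\Xi:=\sum\nolimits_j\min(X_j,h)\,\one[X_j>\theta]\qquad\text{satisfies}\qquad\E[\Xi]=\theta\nu(\theta)+\int_\theta^h\nu\le\delta .
\end{equation}

\noindent\textbf{The game.} There are steps $s=0,\dots,D-1$ and a set of \emph{items}. Each item has a weight $w$, a volume $v$, a release step, and an independent random length $\ell\in\{0,\dots,D\}$. It is \emph{long} if $\ell\ge1$.

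The player starts items one at a time, and may leave items unstarted. An item started in step $s$ earns $w(1-sh)$. If it is long, it \emph{holds} a machine until the end of step $s+\ell-1$. The player learns at once whether the item is long, and learns its length when it releases the machine. Let $b_s$ be the number of machines held at the beginning of step $s$. In the game with \emph{slack} $x$, an item may be started in step $s$ only if
\begin{enumerate}
\item[(R1)] its release step is at most $s$,
\item[(R2)] fewer than $m$ machines are held, and
\item[(R3)] the total volume started in step $s$ remains at most $(m-b_s)h+x$.
\end{enumerate}
We write $\val(G,x)$ for the optimal expected earnings in game $G$ with slack $x$.

In the game $G_0$, the items are the jobs. Job $j$ has weight $w_j$, release step $\lfloor r_j/h\rfloor$, and volume $v_j=\E[Y_j]$, where $Y_j=X_j\one[X_j\le\theta]$. Its length $\ell_j$ is the number of $i\in\{1,\dots,D\}$ with $X_j>ih$.

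\begin{lemma}\label{lem:relax}
$\val(G_0,3\zeta)\ge R^*-\delta$.
\end{lemma}
\begin{proof}
The player simulates an optimal policy. When the policy starts job $j$ in $[sh,(s+1)h)$, the player starts item $j$ in step $s$. As soon as $\ell_j$ is known, the player draws $X_j$ from its distribution conditioned on $\ell_j$. If an item holds a machine in step $s$, then the corresponding job completes after time $(s+1)h$. So the player always has the information needed to continue the simulation, and (R1) and (R2) hold.

Jobs of length at most $\theta$ that start in step $s$ are processed within $[sh,(s+1)h+\theta)$ on at most $m-b_s$ machines. Hence the $Y_j$ of the jobs started in step $s$ sum to at most $(m-b_s)h+m\theta\le(m-b_s)h+\zeta$.

The partial sums of $Y_j-v_j$, in order of starting, form a martingale with variance at most $\theta\sum_jv_j\le5m\theta$. By Doob's inequality, it stays in $[-\zeta,\zeta]$ except with probability $5m\theta/\zeta^2\le\delta$. In that case (R3) holds with slack $3\zeta$, and the player earns at least the reward of the policy. If (R3) is about to be violated, the player stops.
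\end{proof}

\noindent\textbf{Bundling.} Describe an item by the vector $z=(w,v,\Pr[\ell=1],\dots,\Pr[\ell=D])$. Its \emph{mass} is $|z|=\|z\|_1$, and its \emph{direction} is $z/|z|$. The total mass in $G_0$ is at most $A$.

Call a job \emph{tiny} if its mass is at most $\kappa$. The \emph{type} of a tiny job consists of its release step and its direction, with each coordinate rounded down to a multiple of $\zeta/(A(D+2))$. There are at most $\tau$ types, and directions within a type are at $\|\cdot\|_1$-distance at most $\zeta/A$.

Within each type, greedily group the jobs into \emph{bundles} of total mass in $[\kappa,2\kappa)$, and discard a remainder of mass less than $\kappa$. Every job that is not tiny forms a bundle of its own. There are at most $N$ bundles.

In the game $G_3$, the items are the bundles. The weight $w_Q$ and volume $v_Q$ of bundle $Q$ are the sums over its jobs. Its length is the first nonzero length among its jobs in a fixed order, or $0$ if there is none.

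We compare $G_0$ with $G_3$ using the following fact, proved in Appendix~\ref{app:perturb}.

\begin{fact}\label{fact:perturb}
Let two games $G,G'$ have the same items and release steps, and total weights at most $2$. If their vectors satisfy $\sum_j\|z_j-z_j'\|_1\le\chi$, then $\val(G',x+\chi)\ge\val(G,x)-3\chi$.
\end{fact}

\begin{lemma}\label{lem:bundle}
$\val(G_3,8\zeta)\ge\val(G_0,3\zeta)-O(\delta)$.
\end{lemma}
\begin{proof}
For each type, fix the direction $d$ of one of its jobs. Let $a_j=|z_j|$, and let $a_Q=\sum_{j\in Q}a_j$. Obtain $G_1$ from $G_0$ by giving each tiny job the vector $a_jd$. Obtain $G_2$ from $G_3$ by giving each bundle of tiny jobs the vector $a_Qd$.

Fact~\ref{fact:perturb} applies to $G_0$ and $G_1$ with $\chi=\zeta$. The true vector of a bundle of tiny jobs differs from $\sum_{j\in Q}z_j$ by at most $a_Q^2$. So the fact applies to $G_2$ and $G_3$ with $\chi=\zeta+2\kappa A\le2\zeta$. It remains to show that $\val(G_2,6\zeta)\ge\val(G_1,4\zeta)-O(\delta)$.

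The player of $G_2$ simulates an optimal strategy for $G_1$, and copies all moves other than starts of tiny jobs. When the strategy starts a tiny job $j$, let $Q$ be the next unstarted bundle of the same type. With probability $a_j/a_Q\le1$, the player starts $Q$ and uses its length as the length of $j$. Otherwise the player reports length $0$. If no bundle of the type is left, $Q$ is an imaginary bundle with vector $\kappa d$, whose length the player draws privately.

Since $(a_j/a_Q)\cdot a_Qd=a_jd$, the reported length has exactly the right distribution, given the past. Likewise, the expected weight, volume and mass started in this move equal those of $j$. Counting imaginary bundles, the player thus earns $\val(G_1,4\zeta)$ in expectation. Every machine held in $G_2$ is also held in the simulation, so (R1) and (R2) hold.

Consider the volume started by the player, including imaginary bundles, minus the volume started in the simulation. This is a martingale. The move for job $j$ adds variance at most $a_ja_Q\le2\kappa a_j$, so the total variance is at most $2\kappa A$. By Doob's inequality, the martingale stays in $[-\zeta,\zeta]$ except with probability $2\kappa A/\zeta^2\le\delta$. In that case (R3) holds with slack $6\zeta$. The player stops if (R3) is about to be violated, which loses at most $2\delta$ in expectation.

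Similarly, for each type, the difference of the started masses is a martingale with variance at most $2\kappa A$. The imaginary mass of this type is at most $\kappa$ plus the absolute value of the final difference. Hence imaginary bundles account for expected earnings of at most $\tau(\kappa+\sqrt{2\kappa A})\le2\delta$.
\end{proof}

The size of the game tree of $G_3$ is bounded in terms of $m$ and $\delta$. So an optimal deterministic strategy for slack $8\zeta$ can be computed by backward induction.

\medskip\noindent\textbf{From the strategy to a policy.} Step $0$ begins at time $h$. In each step, the policy executes the bundles chosen by the strategy one after another. It then waits, if necessary, until the step has lasted time $h$. Thus step $s$ begins no earlier than $(s+1)h$, and release dates are respected.

To execute a bundle $Q$, list schedule its jobs in their fixed order on the machines that are not held. Whenever a job of $Q$ has run for time $\theta$ without completing, begin a \emph{pause}. During a pause no job is started. It lasts until every job of $Q$ in process has completed or has run for time $2h$. At this point the policy knows which started jobs of $Q$ are long, that is, longer than $h$.
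\begin{itemize}
\item If none is long, the execution resumes.
\item If exactly one is long, it is the first long job of $Q$, and its machine is held. The unstarted jobs of $Q$ are abandoned.
\item If two or more are long, the policy \emph{aborts} and starts no further job.
\end{itemize}
If no long job is found, the execution ends when all jobs of $Q$ have completed.

Consider a long job started in step $s'$. By the end of step $s\ge s'$, it has completed or has run for time at least $(s-s'+2)h$. For $s<D-1$, its machine is released at the end of step $s$ exactly if it is still held and $X_j\le(s-s'+2)h$. So the policy has the information that the strategy needs, and a released machine is indeed idle.

\begin{lemma}\label{lem:implement}
This policy has expected reward at least $\val(G_3,8\zeta)-O(m\delta)$.
\end{lemma}
\begin{proof}
An abort requires two long jobs in one bundle of tiny jobs. This has probability at most $\sum_Qa_Q^2\le2\kappa A\le\delta$, where the sum is over such bundles. At most $m$ long bundles are started per step, so the abandoned weight is at most $2\kappa mD\le\delta$. It remains to bound the delays when there is no abort.

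Let $Y_Q$ and $\Xi_Q$ be the contributions of the jobs of $Q$ to $\sum_jY_j$ and to $\Xi$. Suppose $Q$ is executed on $g\ge1$ machines. Each job takes part in at most one pause, and each pause involves a job longer than $\theta$. So the pauses of $Q$ last at most $2\Xi_Q$ in total.

Outside pauses, job $j$ runs for time at most $\min(X_j,\theta)$, and all $g$ machines are busy until the last start. After the last start, at most $\theta$ time is spent outside a pause. Since $\sum_{j\in Q}\min(X_j,\theta)\le Y_Q+\Xi_Q$, the execution of $Q$ takes time at most
\[
v_Q/g+|Y_Q-v_Q|+\theta+3\Xi_Q .
\]

If no long bundle is started in step $s$, then $g=m-b_s$ throughout the step. By (R3), the terms $v_Q/g$ of this step then sum to at most $h+8\zeta$. If a long bundle $Q$ is started, they sum to at most $mh+8\zeta\le m\Xi_Q+8\zeta$. Consequently, every job started in step $s$ starts by time $sh+\Theta$, where
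\[
\Theta=2h+8\zeta D+N\theta+\sum\nolimits_Q|Y_Q-v_Q|+(m+3)\,\Xi .
\]
The variance of $Y_Q$ is at most $\theta v_Q$. Hence $\sum_Q\E|Y_Q-v_Q|\le\sum_Q\sqrt{\theta v_Q}\le\sqrt{5mN\theta}\le\delta$. Together with \eqref{eq:gap} and $h,\zeta D,N\theta\le\delta$, this gives $\E[\Theta]=O(m\delta)$. As the total weight is $1$, the delays reduce the reward by at most $\Theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:horizon}]
By Lemmas~\ref{lem:relax}, \ref{lem:bundle} and~\ref{lem:implement}, the policy has expected reward at least $R^*-O(m\delta)$. Choosing $h$ and forming the bundles take time $f(m,\delta)$ times a fixed polynomial, and so does solving $G_3$.
\end{proof}

\section{The approximation scheme}\label{sec:main}

We can now derive the main result.

\begin{theorem}\label{thm:main}
Let $\eps,\gamma\in(0,\frac12]$ and $1\le k\le(1-\gamma)m$. For independent jobs with arbitrary finite distributions, weights and release dates, one can compute a policy for $m$ machines with expected cost at most $\OPT_m+\eps\,\OPT_k$. Computing and executing the policy take time $f(\eps,\gamma)$ times a fixed polynomial in the input size.
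\end{theorem}
\begin{proof}
Divide $\eps$ by a sufficiently large constant depending on $\gamma$. Apply Theorem~\ref{thm:many} if $m\ge m_0$, and Theorem~\ref{thm:few} otherwise. In the second case, $m$ is bounded in terms of $\eps$ and $\gamma$.
\end{proof}

\begin{corollary}\label{cor:aug}
For every fixed $\eps>0$ and all $m\ge1$, one can compute in polynomial time a policy for $\lceil(1+\eps)m\rceil$ machines with expected cost at most $(1+\eps)\OPT_m$.
\end{corollary}
\begin{proof}
We may assume $\eps\le\frac12$. Apply Theorem~\ref{thm:main} to $m'=\lceil(1+\eps)m\rceil$ machines, with $k=m$ and $\gamma=\eps/(1+\eps)$. Then use $\OPT_{m'}\le\OPT_m$.
\end{proof}

\begin{corollary}\label{cor:most}
For every fixed $\eps>0$, there is a polynomial-time algorithm that uses no extra machines and has the following property. For every set of $n$ jobs, its expected cost is at most $(1+\eps)\OPT_m$ for all but at most $\eps\log_2(2n)$ of the values $m=2,4,8,\dots$.
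\end{corollary}
\begin{proof}
On one machine, list scheduling in order of $r_j+\mu_j$ gives $\E[C_j]\le2n(r_j+\mu_j)$. Hence $\OPT_1\le2n\,\OPT_m$ for every $m$. So $\OPT_{m/2}>2^{1/\eps}\OPT_m$ holds for at most $\eps\log_2(2n)$ of the values $m=2,4,8,\dots$. For the others, apply Theorem~\ref{thm:main} with $k=m/2$, $\gamma=\frac12$ and an error parameter of at most $\eps2^{-1/\eps}$.
\end{proof}

\section*{Conclusions}

By Theorem~\ref{thm:main}, the optimal adaptive policy can be approximated to any precision unless the optimum changes by an unbounded factor when a small fraction of the machines is removed. Any hardness of approximation must therefore come from instances with this kind of sensitivity, and the theorem gives no constant ratio for them. We leave open whether one extra machine suffices for all $m$, and whether the tower in the running time can be avoided.

\begin{thebibliography}{99}\small
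\bibitem{Afrati} F.~Afrati, E.~Bampis, C.~Chekuri, D.~Karger, C.~Kenyon, S.~Khanna, I.~Milis, M.~Queyranne, M.~Skutella, C.~Stein, and M.~Sviridenko. Approximation schemes for minimizing average weighted completion time with release dates. In \emph{FOCS}, 1999.
\bibitem{AHSU25} A.~Antoniadis, R.~Hoeksma, K.~Schewior, and M.~Uetz. Stochastic scheduling with Bernoulli-type jobs through policy stratification. arXiv:2505.03349, 2025.
\bibitem{ASV26} M.~von Aspern, A.~S.~Schulz, and E.~Vairo. Via a new LP relaxation: Stronger performance guarantees for WSEPT, and an LP-based proof of Kawaguchi \& Kyan. arXiv:2611.30731, 2026.
\bibitem{BGK11} A.~Bhalgat, A.~Goel, and S.~Khanna. Improved approximation results for stochastic knapsack problems. In \emph{SODA}, 2011.
\bibitem{FLX18} H.~Fu, J.~Li, and P.~Xu. A PTAS for a class of stochastic dynamic programs. In \emph{ICALP}, 2018.
\bibitem{GMZ23} A.~Gupta, B.~Moseley, and R.~Zhou. Minimizing completion times for stochastic jobs via batched free times. In \emph{SODA}, 2023.
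\bibitem{Hwang} J.~Hwang. A QPTAS for stochastic scheduling of Bernoulli jobs. arXiv:2610.11481, 2026.
\bibitem{IMP15} S.~Im, B.~Moseley, and K.~Pruhs. Stochastic scheduling of heavy-tailed jobs. In \emph{STACS}, pages 474--486, 2015.
\bibitem{JS18} S.~J\"ager and M.~Skutella. Generalizing the Kawaguchi-Kyan bound to stochastic parallel machine scheduling. In \emph{STACS}, 2018.
\bibitem{KG71} J.~Keilson and H.~Gerber. Some results for discrete unimodality. \emph{Journal of the American Statistical Association}, 66:386--389, 1971.
\bibitem{LY13} J.~Li and W.~Yuan. Stochastic combinatorial optimization via Poisson approximation. In \emph{STOC}, 2013.
\bibitem{MRW84} R.~H.~M\"ohring, F.~J.~Radermacher, and G.~Weiss. Stochastic scheduling problems I: General strategies. \emph{Zeitschrift f\"ur Operations Research}, 28:193--260, 1984.
\bibitem{MSU99} R.~H.~M\"ohring, A.~S.~Schulz, and M.~Uetz. Approximation in stochastic scheduling: The power of LP-based priority policies. \emph{Journal of the ACM}, 46:924--942, 1999.
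\bibitem{MPUZ} B.~Moseley, K.~Pruhs, M.~Uetz, and R.~Zhou. Minimizing completion times of stochastic jobs on parallel machines is hard. arXiv:2601.17425, 2026.
\bibitem{Rothkopf} M.~H.~Rothkopf. Scheduling with random service times. \emph{Management Science}, 12:707--713, 1966.
\bibitem{SSU16} M.~Skutella, M.~Sviridenko, and M.~Uetz. Unrelated machine scheduling with stochastic processing times. \emph{Mathematics of Operations Research}, 41:851--864, 2016.
\bibitem{SW00} M.~Skutella and G.~J.~Woeginger. A PTAS for minimizing the total weighted completion time on identical parallel machines. \emph{Mathematics of Operations Research}, 25:63--75, 2000.
\bibitem{Smith} W.~E.~Smith. Various optimizers for single-stage production. \emph{Naval Research Logistics Quarterly}, 3:59--66, 1956.
\end{thebibliography}

\appendix
\section{Deferred Proofs}

\subsection{Proof of Fact~\ref{fact:free}}\label{app:facts}
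\begin{proof}
For (i), the quantity $\sum_{j\in P}\min(X_j,T)/T$ is non-decreasing in $P$ and non-increasing in $T$.

For (ii), job $j$ is in process for at most $\min(X_j,T)$ time within the given set. So $\sum_{j\in P}\min(X_j,T)\ge mT$.

For (iii), at every time in $[e,S_j)$ the next job of the list is eligible. So all machines are busy with jobs of $P$, and (ii) applies.

For (iv), let $S'$ be the other schedule, and suppose $S_i\le S_i'$ for all jobs $i$ before $j$. At time $S_j'$, fewer than $m$ of these jobs are unfinished in $S'$, and hence also in the list schedule. Job $j$ is eligible by then, and its predecessor has been started. Thus $S_j\le S_j'$.
\end{proof}

\subsection{Proof of Fact~\ref{fact:perturb}}\label{app:perturb}
\begin{proof}
Couple the two lengths of each item $j$, independently across items, so that they differ with probability at most $\|z_j-z_j'\|_1$. In $G'$, play an optimal strategy for $G$, and stop if a history occurs that is impossible in $G$. The volume of any set of items changes by at most $\chi$, so this strategy is legal with slack $x+\chi$.

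With probability at least $1-\chi$, all lengths agree. In that case the two plays coincide, and their earnings differ by at most $\chi$. Otherwise we lose at most the total weight, which is at most $2$.
\end{proof}

\end{document}
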